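\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\title{Nearly expanding Cayley graphs can have\\ a nearly maximal mixing window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Peres conjectured that the random walk on transitive expanders of bounded degree has cutoff, that is, its mixing window is $o(\tmix)$. On Ramanujan graphs the window has order $\sqrt{\tmix}$. We construct Cayley graphs of fixed degree on $n$ vertices, with spectral gap at least $(\log\log n)^{-C}$, whose mixing window is at least $\tmix/(\log\log n)^2$. The same holds for the non-backtracking random walk.

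This does not settle the conjecture, but it shows that the conjecture fails if both its hypothesis and its conclusion are changed by powers of $\log\log n$. In particular, no bound of the form $\tmix^{1-c}\,\trel^{C}$ holds for the mixing window of transitive graphs of bounded degree.
\end{abstract}

\section{Introduction}
\subsection{Background and definitions}

An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose second largest eigenvalue in absolute value is $\lambda<d$. A family of such graphs is a family of \emph{expanders} if $d$ is fixed and $d-\lambda$ is bounded away from $0$. Alon, Benjamini, Lubetzky and Sodin \cite{ABLS} determined the exponential rate at which the non-backtracking random walk on an $(n,d,\lambda)$-graph converges to the uniform distribution, and compared it with the rate $\lambda/d$ of the simple random walk. These rates govern the walks once they are close to equilibrium. The present paper concerns the transition to equilibrium itself.

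Let $\dist(t)$ be the total variation distance between the uniform distribution and the law at time $t$ of the lazy simple random walk, which stays put with probability $1/2$ at each step. Our graphs are transitive, so the starting vertex is immaterial. Let $\trel$ be the inverse of the spectral gap of this walk, and set
\[
\tmix(\epsilon)=\min\{t:\dist(t)\le\epsilon\}~,\qquad \tmix=\tmix(1/4)~.
\]
For $\epsilon<1/2$, the \emph{mixing window} is $\tmix(\epsilon)-\tmix(1-\epsilon)$. It is always $O_\epsilon(\tmix)$, and a sequence of graphs has \emph{cutoff} if it is $o(\tmix)$ for every fixed $\epsilon$. Define $\widetilde{\dist}(t)$ in the same way for the vertex occupied at time $t$ by the non-backtracking walk, and let $\widetilde{t}_{\mathrm{mix}}(\epsilon)$ be the least $t$ such that $\widetilde{\dist}(s)\le\epsilon$ for all $s\ge t$.

Lubetzky and Sly \cite{LS10} used the non-backtracking walk to prove cutoff on random regular graphs, and Lubetzky and Peres \cite{LP} used it to prove cutoff on all non-bipartite Ramanujan graphs. In both cases the window of the simple walk has order $\sqrt{\log n}$, while $\tmix$ has order $\log n$. There are expanders without cutoff \cite{LS11}, but those examples are far from transitive. The central open problem in the subject is the conjecture of Peres that \emph{every family of transitive expanders has cutoff}; see \cite[Question 5]{LevinPeres} and \cite{Salez}.

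Several general theorems suggest a quantitative form of this conjecture. The bound
\begin{equation}\label{eq-sqrt}
\tmix(\epsilon)-\tmix(1-\epsilon)\le C_\epsilon\sqrt{\trel\,\tmix}
\end{equation}
holds for birth-and-death chains \cite{DLP} and for trees \cite{BHP}. Very recently it was proved, in continuous time, for abelian Cayley graphs of at most logarithmic degree \cite{BHS} and for nilpotent Cayley graphs under a degree condition \cite{HHS}. Salez \cite{Salez} showed that cutoff on expanders is equivalent to an estimate on the variance of the information content of the walk, and raised the possibility of a universal estimate of this kind for transitive expanders. There are Cayley graphs with $\trel=O(1)$ and no cutoff, for instance those of \cite{BHS}, but their degrees tend to infinity. We know of no earlier transitive graphs of bounded degree with $\trel=\tmix^{o(1)}$ and a window exceeding $\tmix^{1/2+c}$ for some $c>0$.

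Logarithms are natural unless a base is shown.

\subsection{Main results}

Our main result gives Cayley graphs of fixed degree which are within powers of $\log\log n$ of being expanders, and whose window is within such a power of the largest possible.

\begin{theorem}\label{thm-1}
There are constants $d$ and $C$, and an infinite sequence of Cayley graphs which are $(n,d,\lambda)$-graphs with
\[
d-\lambda\ge(\log\log n)^{-C}~,
\]
for which the following holds. For every $A>0$ there is an $\epsilon\in(0,1/2)$ such that, for all large $n$ in the sequence,
\begin{equation}\label{eq-main}
\tmix(\epsilon)\ \ge\ \Big(1+\frac{A}{(\log\log n)^2}\Big)\,\tmix(1-\epsilon)~.
\end{equation}
\end{theorem}

By counting and by the spectral bound, for fixed $\epsilon$ both mixing times lie between $\Omega(\log n)$ and $(\log n)(\log\log n)^{O(1)}$. Thus $\trel$ is polylogarithmic in $\tmix$, and the window is $\tmix^{1-o(1)}$. This rules out \eqref{eq-sqrt} and every polynomial weakening of it.

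\begin{corollary}\label{cor-poly}
There are $d$ and $\epsilon$ such that, for all constants $c,C>0$, the inequality
\[
\tmix(\epsilon)-\tmix(1-\epsilon)\le C\,\tmix^{1-c}\,\trel^{C}
\]
fails for infinitely many Cayley graphs of degree $d$.
\end{corollary}

The window of order $\sqrt{\log n}$ on Ramanujan graphs is caused by backtracking: the non-backtracking walk there has a window of only $O(\log\log n)$ \cite{LP}. In our graphs, forbidding backtracking does not remove the large window.

\begin{theorem}\label{thm-2}
For the graphs of Theorem \ref{thm-1}, the same assertion holds with $\widetilde{t}_{\mathrm{mix}}$ in place of $\tmix$.
\end{theorem}

These results fall short of a counterexample to the conjecture in two respects. The spectral gap tends to $0$, and we do not show that cutoff fails, since the factor in \eqref{eq-main} tends to $1$. They do show that a proof of the conjecture cannot save a power of $\tmix$ at a cost polynomial in $\trel$.

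We outline the construction. The group contains an element $z$ which acts on about $p\log p$ pairs of coordinates in $\F_p$ by the same shear, $(b,a)\mapsto(b,a+b)$. The number of net applications of $z$ is a one-dimensional random walk $\beta$. Small increments of $b$ spread each $a$-coordinate over an interval whose length is proportional to the range of $\beta$. This range is not concentrated, so the entropy of the walk fluctuates by a constant \emph{per coordinate}. Ordinarily $\beta\bmod p$ would be visible in a cyclic quotient, which would ruin the spectral gap. We prevent this by placing $z$ in a small space of operators spanned by operators of rank one, essentially a space of Hankel matrices. The rank-one operators restore the gap without erasing the effect of $\beta$.

Several ingredients have precedents. The range of a one-dimensional walk is also what prevents cutoff for the lamplighter walk on a cycle (see \cite{PR}), where $\trel$ and $\tmix$ have the same order. The link between codes and expansion in semidirect products is due to Alon, Lubotzky and Wigderson \cite{ALW}. Placing the generators of different subgroups at distant sites of a lamplighter is an idea of Brieussel \cite{Brieussel} and of Brieussel and Zheng \cite{BZ}.

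Section \ref{sec::graphs} defines the graphs and bounds their spectral gap. Theorems \ref{thm-1} and \ref{thm-2} are proved in Sections \ref{sec::window} and \ref{sec::nb}, and Section \ref{sec::conclusion} lists open problems.

\section{The graphs and their spectral gap}\label{sec::graphs}

Throughout, $p$ is a large prime, and
\[
q=p^2~,\quad \F=\F_q~,\quad k=\lceil\log_2p\rceil~,\quad m=4p-1~,\quad \Lambda=\SL_2(\F_p)~,\quad X=\mathbb{P}^1(\F_p)~.
\]
Vector spaces and tensor products are over $\F$. The letters $c,C$ denote positive absolute constants, and from now on $\lambda$ usually denotes an element of $\Lambda$.

\subsection{Two modules}

\begin{lemma}\label{lem-modules}
There are $\Lambda$-modules $M$ and $W$ of dimensions $p$ and $m$, where $M$ is a direct summand of $W$ with equivariant projection $\pi:W\to M$, an equivariant bilinear map $\circ:W\times W\to M$, and vectors $\omega_0,\omega\in W$, such that the following hold with $e=\pi(\omega)$.
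\begin{enumerate}[(a)]
\item $M$ is spanned by vectors $\delta_\xi$, $\xi\in X$, which $\Lambda$ permutes transitively. The only linear relation among them is $\sum_\xi\delta_\xi=0$.
\item $\omega_0$ is $\Lambda$-invariant, and $\omega_0\circ y=\pi(y)$ for all $y\in W$.
\item $\omega\circ y\in\F e$ for all $y\in W$.
\item If $\lambda\in\Lambda$ is uniform and $\varphi\ne0$ is a linear functional on $W$, then $\Pr[\varphi(\lambda\omega)=0]\le8/p$.
\item The line $\F\lambda e$ takes $p^2-p$ values, and any $p$ of these lines are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ and $M_2$ be the duals of the spaces of binary forms over $\F$ of degrees $p-1$ and $2p-2$. For $y\in\F^2$, let $e_y\in M$ and $e'_y\in M_2$ be the evaluations at $y$. If $y\in\F_p^2\setminus\{0\}$, these depend only on the line $\xi\in X$ through $y$, and we call them $\delta_\xi$ and $\delta'_\xi$.

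A form of degree $p-1$ is determined by its values on $X$. These values sum to $0$, since every monomial of degree $p-1$ sums to $0$ over $\F_p^2$. By comparing dimensions, the forms of degree $p-1$ are exactly the functions on $X$ with sum $0$. This proves (a).

As $|X|\neq0$ in $\F$, the invariant bilinear form $\sum_\xi f(\xi)g(\xi)$ is non-degenerate on these functions. So each $y\in M$ is represented by a unique form $f_y$, with $y(g)=\sum_\xi f_y(\xi)g(\xi)$. Fix $w\in\F^2$ whose coordinates are independent over $\F_p$, and let $\bar w$ be its Galois conjugate. Put
\[
W=M\oplus M\oplus M_2~,\qquad \omega_0=\Big(0,0,\sum_\xi\delta'_\xi\Big)~,\qquad \omega=(e_w,e_{\bar w},e'_w)~,
\]
and let $\pi$ be the projection onto the first summand. For $x=(x_1,x_2,x_3)$ and $y=(y_1,y_2,y_3)$ in $W$, let $x\circ y$ be the functional $g\mapsto x_3(f_{y_1}g)$. Then (b) is immediate, and $\omega\circ y=f_{y_1}(w)e_w$ gives (c).

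The group $\Lambda$ is transitive on the $p^2-p$ points of $\mathbb{P}^1(\F)\setminus X$, and a non-zero form of degree $p-1$ has at most $p-1$ projective zeros. This gives (e).

In (d), $\varphi$ is a triple of forms $(f_1,f_2,f_3)$, not all zero. With probability at least $1-2/p$, the numbers $f_1(\lambda w),f_2(\lambda\bar w),f_3(\lambda w)$ are not all zero. The stabilizer of the line $\F w$ is a torus, whose elements act by $w\mapsto\theta w$ and $\bar w\mapsto\theta^{-1}\bar w$, where $\theta^{p+1}=1$. Multiplying $\lambda$ on the right by such an element turns $\varphi(\lambda\omega)$ into
\[
\theta^{-2}f_1(\lambda w)+\theta^{2}f_2(\lambda\bar w)+\theta^{-4}f_3(\lambda w)~.
\]
If the three numbers are not all zero, this vanishes for at most $6$ of the $p+1$ values of $\theta$.
\end{proof}

\subsection{The lamp group}

Let $u$ be an integer with $4k\le u\le5k$, to be chosen in \eqref{eq-u} below. Let
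\[
U=Z\oplus U_0~,\qquad Z=\F^k\oplus\F^k~,\qquad \dim U=u~,
\]
and let $\iota_1,\iota_2:\F^k\to Z$ be the two inclusions. Write $v_1,\ldots,v_k$ for the standard basis of $\F^k$, and fix a $k$-dimensional subspace $U_1\subset U_0$. Define the group
\[
N=\big(\Hom(\F^k,U)\otimes W\big)\times\big(\F^k\otimes W\big)\times\big(U\otimes M\big)
\]
by the rule
\[
(T,b,a)(T',b',a')=(T+T',\,b+b',\,a+a'+T*b')~,\qquad (c\otimes x)*(s\otimes y)=cs\otimes(x\circ y)~.
\]

Let $B$ be the group of signed permutation matrices on $\F^k$. It acts on $U$ through both copies of $\F^k$ in $Z$, and trivially on $U_0$. Let $P$ be the group of elements of $\SL(U)$ which fix $Z$ pointwise, and let $P$ act trivially on $\F^k$. Then $L=\Lambda\times(P\rtimes B)$ acts on $N$ by automorphisms, and we set
\[
H=N\rtimes L~,\qquad\text{so that}\qquad |H|=|L|\,q^{(uk+k)m+up}~.
\]
Since $\dim U_0>k$, the group $P$ is transitive on $U\setminus Z$, and also on the linear maps $\F^k\to U$ which are injective modulo $Z$.

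We single out two subgroups and two elements of $H$. By Lemma \ref{lem-modules}(c),
\[
Q=\{(c\otimes\omega,\ s\otimes\omega,\ \alpha\otimes e):\ c\in\Hom(\F^k,U_1),\ s\in\F^k,\ \alpha\in U_1\}
\]
is a subgroup of $N$. Embed $\SL(U_1)$ in $P$ by letting it act trivially on a complement of $U_1$ in $U_0$. Then $\SL(U_1)\times B$ normalizes $Q$, and we put $K=Q\rtimes(\SL(U_1)\times B)$. Finally, fix $\xi_0\in X$ and let
\[
z=(\iota_1\otimes\omega_0,0,0)~,\qquad y_0=(0,\ v_1\otimes\delta_{\xi_0},\ \iota_2v_1\otimes\delta_{\xi_0})~,\qquad \sigma=y_0\cdot(-1)~,
\]
where $-1\in B$. The element $z$ commutes with $L$. As $-1$ conjugates $y_0$ to its inverse, $\sigma$ is an involution.

\begin{lemma}\label{lem-diam}
The groups $K$ and $L$ have symmetric generating sets $S_K$ and $S_L$ of bounded size, for which the diameters are $k^{O(1)}$. Consequently there is a $\tau=k^{O(1)}$, independent of $u$, such that both lazy walks are within $p^{-10}$ of uniform in total variation after $\tau$ or more steps.
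\end{lemma}

\begin{proof}
The groups $\SL_r(\F_{q'})$, over all $r\ge2$ and all prime powers $q'$, are uniform expanders with respect to generating sets of bounded size \cite[Theorem 3.9]{Lubotzky}. Hence $\Lambda$, $\SL(U_0)$ and $\SL(U_1)$ have diameter $O(k^3)$. A transposition, a $k$-cycle and a sign change generate $B$ with diameter $k^{O(1)}$.

We have $P=\Hom(U_0,Z)\rtimes\SL(U_0)$. An element of $\Hom(U_0,Z)$ is a sum of at most $2k$ matrices with one non-zero row. These matrices form two orbits under $\SL(U_0)\times B$, so two more generators suffice for $L$.

In the same way, one generator suffices for the $c$-coordinate of $Q$, and one for its $\alpha$-coordinate. For the $s$-coordinate, use $(1,2,\ldots,2^{k-1})$ and a multiple of it by a scalar outside $\F_p$. Commutators with sign changes, followed by permutations, turn the first vector into every $2^jv_i$ with $1\le i,j\le k$. Every element of $\F_p$ is a sum of distinct powers $2^j$ with $1\le j\le k$. The second vector supplies the remaining multiples of $v_i$.

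The last assertion holds because a Cayley graph of bounded degree has spectral gap at least $c/\mathrm{diam}^2$, and $\log|K|$ and $\log|L|$ are $O(k^3)$.
\end{proof}

\begin{lemma}\label{lem-kazhdan}
Let $v$ be a vector in a unitary representation of $H$. If $\|gv-v\|\le\eta$ for all $g\in K\cup L$, then $\|gv-v\|\le25\eta$ for all $g\in H$.
\end{lemma}

\begin{proof}
Fix a non-trivial additive character $\psi$ of $\F$. The characters of an $\F$-vector space are the functions $\psi\circ\varphi$ with $\varphi$ linear. The average of such a character over a subspace is $1$ if $\varphi$ vanishes on the subspace, and $0$ otherwise.

Let $\gamma=(\lambda,g)$ be uniform in $L$. A given non-zero functional on $U$ vanishes on $gU_1$ with probability at most $2/q$, by the transitivity of $P$ on $U\setminus Z$. Together with Lemma \ref{lem-modules}(d), this has two consequences. A given non-zero functional on the central subgroup $U\otimes M$ of $N$ vanishes on $\gamma(Q)\cap(U\otimes M)=gU_1\otimes\lambda e$ with probability at most $1/2$. A given non-zero functional on $N/(U\otimes M)$ vanishes on the image of $\gamma(Q)$ with probability at most $1/2$.

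Every element of $\gamma(Q)$ moves $v$ by at most $3\eta$. The average of a uniform element of $gU_1\otimes\lambda e$, taken also over $\gamma$, is an operator of norm at most $1/2$ on the orthogonal complement of the $(U\otimes M)$-invariant vectors. Hence the projection $v'$ of $v$ onto those invariant vectors satisfies $\|v-v'\|\le6\eta$.

This projection commutes with $H$, so $K\cup L$ moves $v'$ by at most $\eta$. The same argument for the abelian group $N/(U\otimes M)$ gives an $N$-invariant vector within $6\eta$ of $v'$. Thus $N$ moves $v$ by at most $24\eta$, and $H=NL$.
\end{proof}

\subsection{The graph}

Put $h_2=k^{30}\tau$ and $h_1=k^{20}h_2$, and let $\ell$ be the least odd integer with $\ell\ge k^3h_1$. Let $G=H^{\Z_\ell}\rtimes\Z_\ell$. An element of $G$ consists of $\ell$ \emph{lamps} with values in $H$, and a \emph{position} in $\Z_\ell$. The \emph{site} of a lamp is its index minus the position. We use the following generators, acting on the right.
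\begin{itemize}
\item Move the position by $\pm1$.
\item Multiply the lamp at site $0$ by an element of $S_K$.
\item Multiply the lamp at one of the sites $-h_1,\ h_1,\ h_1+2h_2$ by an element of $S_L$. We call these three sites the \emph{mixers}.
\item Multiply the lamp at site $h_1+h_2$ by $\sigma$.
\item Multiply all the lamps at sites outside $[-h_1,h_1+2h_2]$ by $z$, or multiply all of them by $z^{-1}$.
\end{itemize}
The number $d$ of generators is bounded, and we pass to a sequence of primes along which it is constant. The number of vertices $n=|G|$ satisfies $\log n=pk^{O(1)}$ and $\log\log n\ge k/2$.

It remains to choose $u$. Set
\[
I=[k]\times X~,\qquad D=|I|=k(p+1)~,\qquad \nu=k^{19}~,\qquad t=\lceil(1+k^{-3})\,m\,d\,\ell\,h_1\rceil~.
\]
Take $u$ so that $(up-km)\log q$ is as close as possible to $D\log(\nu\sqrt{p\ell h_1})$. The latter is $(\frac14+o(1))kp\log q$, so $u=(\frac{17}4+o(1))k$, which is in the permitted range. Changing $u$ by $1$ changes the former by $p\log q\le2kp$, and therefore
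\begin{equation}\label{eq-u}
(up-km)\log q=D\log(\nu\sqrt t)+O(kp)~.
\end{equation}

\begin{lemma}\label{lem-gap}
All non-trivial eigenvalues of this Cayley graph have absolute value at most $d-k^{-O(1)}$.
\end{lemma}

\begin{proof}
Let $v\in\ell^2(G)$ be a unit eigenvector orthogonal to the constants, with eigenvalue $\mu$. Summing over the generators $s$, we have $\sum_s\|sv\mp v\|^2=2(d\mp\mu)$.

Let $\eta=\max_s\|sv-v\|$. By Lemma \ref{lem-diam}, and since $\ell=k^{O(1)}$, every element of $K$ or $L$ placed in a single lamp is a word of length $k^{O(1)}$. By Lemma \ref{lem-kazhdan}, every element of $H$ placed in a single lamp moves $v$ by at most $k^{O(1)}\eta$. Hence so does every element of $G$. The average of $gv$ over $g\in G$ is $0$, so $\eta\ge k^{-O(1)}$. This bounds $d-\mu$ from below.

If $s$ is the generator which moves the position, then $s^\ell=1$ and $\ell$ is odd. So $2=\|s^\ell v+v\|\le\ell\|sv+v\|$, and $d+\mu\ge2/\ell^2$.
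\end{proof}

\section{The mixing window}\label{sec::window}

\noindent\textbf{Proof of Theorem \ref{thm-1}.}
The assertion on eigenvalues is Lemma \ref{lem-gap}. Fix $A\ge1$, and put $t_+=\lceil(1+A/k^2)t\rceil$. We prove the following two lemmas.

\begin{lemma}\label{lem-upper}
There is an $\epsilon>0$ such that $\dist(t+\ell^3)\le1-\epsilon$ for all large $p$.
\end{lemma}

\begin{lemma}\label{lem-lower}
There is an $\epsilon=\epsilon(A)>0$ such that $\dist(t_+)>\epsilon$ for all large $p$.
\end{lemma}

Since $\ell^3=o(t/k^2)$ and $\log\log n\ge k/2$, these lemmas, with $5A$ in place of $A$, give \eqref{eq-main}. In their proofs $R$ is a large constant, fixed before $p$ tends to infinity. The constants $c,C$, and those implicit in $O(\cdot)$, depend on neither $R$ nor $A$. We say that an event is \emph{very likely} if it fails with probability $O(p^{-1/2})$. Such an event, if it concerns one lamp, holds for all $\ell$ lamps at once with probability $1-o(1)$.

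\subsection{The history of a lamp}

At each step, the lazy walk picks a generator and applies it with probability $1/2$. We call the step a $K$-step, an $L$-step, a $\sigma$-step or a $z$-step according to the generator picked. The \emph{schedule} is the record of all the steps, except that for $K$-steps and $L$-steps it records only their type and site. Given the schedule, the lamps are independent.

The exponents of $z$ in successive $z$-steps are independent, and equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. They are independent of the rest of the schedule. Let $\mathcal{W}_i$ be the sum of the first $i$ of them.

Fix a lamp. Its site performs a lazy random walk on $\Z_\ell$, which moves in each direction with probability $1/(2d)$.

\begin{definition}
A \emph{big visit} is a maximal stay of the site in the open arc $(-h_1,h_1)$ during which it meets $0$. A \emph{small visit} is a maximal stay in $(h_1,h_1+2h_2)$ during which it meets $h_1+h_2$. The periods before, between and after the visits are \emph{pauses}.
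\end{definition}

The lamp is affected only by $K$-steps during a big visit, only by $\sigma$-steps during a small visit, and only by $L$-steps and $z$-steps during a pause. A pause is \emph{long} if at least $\tau$ of its $L$-steps affect the lamp. A small visit is \emph{active} if it multiplies the lamp by $\sigma$; otherwise it has no effect. A visit is \emph{regular} if the pauses on both sides of it are long and, in the case of a big visit, it contains at least $\tau$ of the $K$-steps which affect the lamp. These notions refer to the walk stopped at time $t$ or at time $t_+$, as appropriate.

\begin{claim}\label{clm-schedule}
The following properties, which do not involve the exponents of $z$, are very likely.
\begin{enumerate}[(i)]
\item The number of big visits is $m+(1+o(1))m/k^3$ by time $t$, and at most $m+2Am/k^2$ by time $t_+$. The number of small visits by time $t_+$ is at most $5\nu D$.
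\item At most $p/k^9$ visits are irregular.
\item Split $[0,t]$ into $3k^2$ equal intervals. In each of them, at least $\nu D/(2k^2)$ regular active small visits begin, and at least $t/(2dk^2)$ of the $z$-steps affect the lamp.
\item For every $s\le t_+$, the number of $z$-steps by time $s$ is $2s/d+o(t)$. At most $Ct/k^3$ of them do not affect the lamp.
\end{enumerate}
\end{claim}

\begin{proof}
The walk on $\Z_\ell$ has relaxation time $O(\ell^2)$, and $t=pk^{O(1)}$. By Chebyshev's inequality, the time it spends at a given site during a given period of length $s\le t_+$ is $s/\ell+O(p^{0.8})$, except with probability $p^{-0.6}k^{O(1)}$. We need this for only $k^{O(1)}$ sites and periods.

Successive excursions from a given site are independent. By gambler's ruin, an excursion from $h_1$ or $-h_1$ starts with a big visit with probability $1/(2dh_1)$. An excursion from $h_1$ or $h_1+2h_2$ starts with a small visit with probability $1/(2dh_2)$. So, up to errors $O(p^{0.9})$, a period of length $s$ contains $s/(d\ell h_1)$ big visits and $s/(d\ell h_2)$ small ones. As $t/(d\ell h_2)=(4+o(1))\nu D$, this gives (i).

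Whenever the lamp is at a mixer, the next step is an $L$-step affecting it with probability at least $1/d$, and starts a visit with probability at most $1/(dh_2)$. Hence, given the past, a pause ends before becoming long with probability at most $\tau/h_2=k^{-30}$. Likewise, a big visit has fewer than $\tau$ of the $K$-steps with probability at most $\tau/h_1$. There are $O(k^{20}p)$ visits, so (ii) follows from Chernoff's bound.

A small visit contains a $\sigma$-step affecting the lamp with probability at least $1-1/h_2$, and is then active with probability $1/2$. The sites not affected by $z$ form a fraction $O(k^{-3})$ of the cycle. With Chernoff's bound, these facts give (iii) and (iv).
\end{proof}

Number the big visits and the active small visits in order. Let $\beta_j$ be the total exponent of $z$ applied to the lamp before visit $j$. By (iv) and the maximal form of Hoeffding's inequality, it is very likely that for all $j$
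\begin{equation}\label{eq-beta}
|\beta_j-\mathcal{W}_{i(j)}|\le\sqrt{t/k}~,
\end{equation}
where $i(j)$ is the number of $z$-steps before visit $j$.

Given the schedule, replace the product of the $L$-steps in each long pause by an independent uniform element of $L$. Replace the product of the $K$-steps in each regular big visit by an independent uniform element of $K$. By Lemma \ref{lem-diam}, this changes the law of the lamp by at most $p^{-8}$ in total variation, and we work with the modified lamp from now on.

Visit $j$ multiplies the lamp by $y_jl_j$, with $y_j\in N$ and $l_j\in L$. Let $\gamma_j=(\lambda_j,g_j)$ be the $L$-component of the lamp at the start of the visit. Since $z$ commutes with $L$, the $N$-component of the lamp is the product of the elements $\gamma_j(y_j)$, in order, with powers of $z$ between them. If visit $j$ is regular, then $\gamma_j$ is uniform and independent of all the other $\gamma_i$ and of all the $y_i$, because both adjacent pauses are long.

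For an active small visit,
\[
\gamma_j(y_j)=\epsilon_j\,(0,\ v_{i_j}\otimes\delta_{\xi_j},\ \iota_2v_{i_j}\otimes\delta_{\xi_j})~,\qquad\epsilon_j=\pm1~.
\]
We call $(i_j,\xi_j)\in I$ its \emph{label}. If the visit is regular, the sign and the label are uniform and independent. For a big visit, put $\omega_j=\lambda_j\omega$ and $e_j=\lambda_je$. Then
\[
\gamma_j(y_j)=(c_j\otimes\omega_j,\ s_j\otimes\omega_j,\ \alpha_j\otimes e_j)~,
\]
where $\im c_j$ and $\alpha_j$ lie in $g_jU_1$. Define
\[
b'=\sum_{\text{small }j}\epsilon_j\,v_{i_j}\otimes\delta_{\xi_j}~,\qquad
b''=\sum_{\text{small }j}\beta_j\epsilon_j\,v_{i_j}\otimes\delta_{\xi_j}~.
\]
By Lemma \ref{lem-modules}(b),(c), the $N$-component of the lamp is $(T,b,a)$, where
\begin{equation}\label{eq-lamp}
\begin{aligned}
T&=\beta\,\iota_1\otimes\omega_0+\sum_{\text{big }j}c_j\otimes\omega_j~,\qquad\qquad b=b'+\sum_{\text{big }j}s_j\otimes\omega_j~,\\
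a&=(\iota_2\otimes1)b'+(\iota_1\otimes1)b''+\sum_{\text{big }j}(\beta_j\,\iota_1s_j+\alpha'_j)\otimes e_j~.
\end{aligned}
\end{equation}
Here $\beta$ is the total exponent of $z$, and $\alpha'_j=\alpha_j+c_js'_j$, where $s'_j\in\F^k$ depends only on $\lambda_j$ and on the later increments of $b$.

The contribution of the regular small visits to $b'$ and $b''$ is described by the integer vectors
\[
V_y=(V'_y,V''_y)=\sum\epsilon_j\,(1,\beta_j)\qquad(y\in I)~,
\]
where the sum is over the regular active small visits with label $y$.

\subsection{A small range delays mixing}

\begin{proof}[Proof of Lemma \ref{lem-lower}]
Let $\mathcal{E}_-$ be the event that $|\mathcal{W}_i|\le\sqrt t/R$ for all $i\le t_+$. By Donsker's theorem, its probability is bounded below by a positive function of $R$.

Consider one lamp at time $t_+$, and a schedule in $\mathcal{E}_-$ which satisfies Claim \ref{clm-schedule} and \eqref{eq-beta}. Then $|\beta_j|\le2\sqrt t/R$ for all $j$. The signs of the regular visits are independent, so by Markov's inequality, with probability at least $1/2$,
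\[
\sum_{y\in I}(V'_y)^2\le20\nu D\qquad\text{and}\qquad\sum_{y\in I}(V''_y)^2\le80\nu Dt/R^2~.
\]
A ball of radius $\rho\sqrt D$ in $\mathbb{R}^D$, with $\rho\ge1$, contains at most $(C\rho)^D$ integer points. This leaves at most $(C\nu\sqrt t/R)^D$ possibilities for $(V_y)_{y\in I}$.

By \eqref{eq-lamp}, the value of the lamp is determined by $(V_y)$ and the following data.
\begin{itemize}
\item Its $L$-component and $\beta\bmod p$, with $p|L|$ possibilities.
\item The sign, the label and $\beta_j\bmod p$ for each irregular active small visit, with at most $p^{3p/k^9}$ possibilities in all.
\item The tuple $(\lambda_j,\ \beta_j\bmod p,\ s_j,\ c_j,\ \alpha'_j)$ for each of at most $m_+=\lfloor m+2Am/k^2\rfloor$ big visits. We pad the list with trivial tuples if there are fewer.
\end{itemize}
The $u\times(k+1)$ matrix $(c_j\mid\alpha'_j)$ has its columns in $g_jU_1$, so it kills one of the at most $2q^k$ lines in $\F^{k+1}$. There are thus at most $2q^{uk+k}$ such matrices, and at most $2p^4q^{uk+2k}$ tuples.

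It follows that, with probability at least $\frac12\Pr[\mathcal{E}_-]-o(1)$, the lamp lies in a fixed set $\Omega\subset H$ with
\begin{align*}
\log\frac{|\Omega|}{|H|}&\le(m_+-m)(uk+2k)\log q-(up-km)\log q+D\log\frac{\nu\sqrt t}{R}+O(kp)\\
&\le CAkp-D\log R~.
\end{align*}
The second line uses \eqref{eq-u}, together with $m_+-m\le8Ap/k^2$, $u\le5k$ and $\log q\le2k$. For $R$ large in terms of $A$, the right side tends to $-\infty$. Each lamp is uniform in $H$ under the stationary distribution, so $\dist(t_+)\ge\frac12\Pr[\mathcal{E}_-]-o(1)$.
\end{proof}

\subsection{A large range speeds up mixing}

Let $f$ be the continuous function which equals $0$ on $[0,\frac13]$, equals $1$ on $[\frac23,\infty)$, and is linear in between. With $t'=2t/d$, let $\mathcal{E}_+$ be the event that
\[
|\mathcal{W}_i-R\sqrt t\,f(i/t')|\le\sqrt t\qquad\text{for all }i\le2t'~.
\]
By Donsker's theorem, its probability is bounded below by a positive function of $R$. We take $R\ge100$.

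Fix a lamp, and stop the walk at time $t$. Given the schedule and the labels, the vectors $V_y$ are independent. Let $\rho_y$ be the largest atom of the conditional law of $V_y$ modulo $p$, and note that $\rho_y\ge1/q$.

\begin{claim}\label{clm-atoms}
It is very likely that either $\mathcal{E}_+$ fails or
\[
\sum_{y\in I}\log\rho_y\le-D\log(R\nu\sqrt t)+Ckp~.
\]
\end{claim}

\begin{proof}
Assume Claim \ref{clm-schedule} and \eqref{eq-beta}. Let $\|\cdot\|$ denote the distance to the nearest integer. For $x=(x_1,x_2)\in(p^{-1}\Z/\Z)^2$, represented in $[-\frac12,\frac12]^2$, put
\[
\Psi(x)=\sum_j\|x_1+x_2\beta_j\|^2~,
\]
where $j$ ranges over the regular active small visits. We bound $\Psi$ from below in three ranges of $x_2$.

\emph{Suppose $|x_2|\ge k^2/\sqrt t$.} Group the intervals of Claim \ref{clm-schedule}(iii) into $k^2$ consecutive triples. In each triple, match $\lceil\nu D/(2k^2)\rceil$ visits $j$ of the first interval with distinct visits $j'$ of the third. Condition on all the exponents of $z$ outside the middle intervals.

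Up to a constant, $\beta_{j'}-\beta_j$ is then the sum $S$ of at least $t/(2dk^2)$ independent exponents. Each has characteristic function $\cos^2(\pi x_2)$ at $x_2$, so $|\E e^{2\pi ix_2S}|\le e^{-ck^2}\le\frac12$. Hence $\E\|x_2(\beta_{j'}-\beta_j)\|^2\ge c$.

The averages of $\|x_2(\beta_{j'}-\beta_j)\|^2$ over the matched pairs of each triple are $k^2$ independent variables in $[0,\frac14]$. By Hoeffding's inequality their sum is at least $ck^2$, except with probability $e^{-ck^2}$. By a union bound, it is very likely that this holds for all $x_2$ in this range. Since
\[
\|x_2(\beta_{j'}-\beta_j)\|^2\le2\|x_1+x_2\beta_j\|^2+2\|x_1+x_2\beta_{j'}\|^2~,
\]
we get $\Psi(x)\ge c\nu D$.

\emph{Suppose $1/(k\sqrt t)\le|x_2|<k^2/\sqrt t$.} There is an integer $1\le r\le k^3$ for which $rx$ lies in the previous range. As $\Psi(rx)\le r^2\Psi(x)$, we get $\Psi(x)\ge c\nu D/k^6$.

\emph{Suppose $|x_2|<1/(k\sqrt t)$, and that $\mathcal{E}_+$ holds.} Then $|\beta_j|\le2R\sqrt t$ for all $j$, so $|x_1+x_2\beta_j|\le\frac34$, and $\|x_1+x_2\beta_j\|\ge\frac13|x_1+x_2\beta_j|$. At least $\nu D/4$ of the visits begin in the first quarter of $[0,t]$, and they satisfy $|\beta_j|\le2\sqrt t$. At least $\nu D/4$ begin in the last quarter, and they satisfy $|\beta_{j'}-R\sqrt t|\le2\sqrt t$. For such $j$ and $j'$, both $|x_1|$ and $R\sqrt t\,|x_2|$ are at most $2(|x_1+x_2\beta_j|+|x_1+x_2\beta_{j'}|)$. Therefore
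\[
\Psi(x)\ge c\nu D\,(x_1^2+R^2t\,x_2^2)~.
\]

Now fix a schedule for which all three bounds hold. Fourier inversion gives
\[
\rho_y\le\frac1{p^2}\sum_x\ \prod_{j\text{ with label }y}|\cos2\pi(x_1+x_2\beta_j)|~.
\]
We have $|\cos2\pi\theta|\le1-4\|2\theta\|^2$, and doubling permutes the frequencies $x$. Each visit has label $y$ independently with probability $1/D$. Averaging over the labels,
\[
\E\rho_y\le\frac1{p^2}\sum_xe^{-4\Psi(x)/D}
\le e^{-c\nu/k^6}+C\Big(\frac1p+\frac1{\sqrt\nu}\Big)\Big(\frac1p+\frac1{R\sqrt{\nu t}}\Big)\le\frac C{R\nu\sqrt t}~,
\]
since $\nu=k^{19}$ and $t=pk^{O(1)}$. By Jensen's inequality, the mean of $\sum_y\log\rho_y$ satisfies the asserted bound.

This sum is a function of at most $5\nu D$ independent labels, and changing one label changes it by at most $2\log q$. By McDiarmid's inequality, it exceeds its mean by $kp$ with probability at most $\exp(-p/k^{O(1)})$.
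\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-upper}]
We show that, on $\mathcal{E}_+$ and outside a very unlikely set of schedules and labels, the conditional law of a given lamp at time $t$ is within $O(p^{-1/2})$ of uniform. Since the lamps are independent given the schedule, the law of the whole lamp configuration then has a part of mass $\Pr[\mathcal{E}_+]-o(1)$ on which it is uniform given the position. This property persists as the walk continues, and after $\ell^3$ further steps the position is within $o(1)$ of uniform. Thus $\dist(t+\ell^3)\le1-\Pr[\mathcal{E}_+]+o(1)$, as required.

So fix a schedule and labels satisfying Claim \ref{clm-schedule} and the inequality of Claim \ref{clm-atoms}. At the end of the last long pause, the $L$-component of the lamp is uniform and independent of the $N$-component. Afterwards the lamp is multiplied by an independent element. It is therefore enough to show that the $N$-component $(T,b,a)$ at the end of the last long pause is nearly uniform. It is given by \eqref{eq-lamp}, with the sums restricted to the earlier visits. These include all the regular ones.

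\medskip\noindent\emph{Selecting $m$ big visits.}
Go through the regular big visits in order. Select visit $j$ if $\omega_j$ is outside the span of the vectors already selected, and the line $\F e_j$ differs from the lines already selected. By Lemma \ref{lem-modules}(d),(e), as long as fewer than $m$ visits have been selected, a visit is rejected with probability at most $8/p+m/(p^2-p)\le13/p$. There are $m+(1+o(1))m/k^3$ regular big visits, so it is very likely that we select $m$ of them.

Call the selected set $\mathcal{S}$. The vectors $\omega_j$, $j\in\mathcal{S}$, form a basis of $W$, and the number $r$ of other big visits is at most $2m/k^3$. Condition on all the $\lambda_j$ of big visits, and on $\gamma_j(y_j)$ for the big visits outside $\mathcal{S}$ and for the irregular small visits. What remains random are the signs of the regular small visits and the triples $(c_j,s_j,\alpha_j)$, $j\in\mathcal{S}$.

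For $j\in\mathcal{S}$, the vector $s_j$ is uniform in $\F^k$ and independent of $(c_j,\alpha_j)$. With probability $1-O(1/q)$, the $c$-coordinate of $y_j$ maps $\F^k$ onto $U_1$. In that case $c_j$ is uniform among the maps which are injective modulo $Z$, and $\alpha_j$ is uniform in $\im c_j$. A uniform element of $\Hom(\F^k,U)$ is injective modulo $Z$ with probability $1-O(1/q)$. So, at a cost of $O(m/q)=O(1/p)$ in total variation, we may assume that each $c_j$ is uniform in $\Hom(\F^k,U)$ and that $\alpha_j$ is uniform in $\im c_j$.

By \eqref{eq-lamp}, $T$ is now uniform, and it determines the $c_j$. The component $b$ is uniform, and is independent of $T$ and of the signs. Write
\[
a=x+\sum_{j\in\mathcal{S}}\alpha'_j\otimes e_j~.
\]
The vector $x$ is a function of $b$ and the signs only. Given $T$, $b$ and the signs, the second term is uniform in the subspace
\[
E_T=\sum_{j\in\mathcal{S}}\im c_j\otimes e_j~.
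\]
Fix $b$. It remains to show that $x$ is nearly uniform modulo $E_T$, on average over $T$.

\medskip\noindent\emph{A collision estimate.}
Let $\tilde x$ be a copy of $x$ with the same $b$ and independent signs, and mark the other quantities in this copy with tildes as well. For $J\subset\mathcal{S}$, let $Y_J$ be the span of $\{e_j:j\in J\}$. We claim that
\begin{equation}\label{eq-collision}
\Pr[x-\tilde x\in U\otimes Y_J]\le q^{k(2|J|+2r+1)}\prod_{y\in I}\rho_y~.
\end{equation}
Let $Y$ be the span of $Y_J$ and of the vectors $e_j$ of the big visits outside $\mathcal{S}$. Let $\Phi:W\to M$ be the linear map with $\Phi\omega_j=\beta_je_j$ for $j\in\mathcal{S}$. Since $b$ is fixed,
\[
\sum_{j\in\mathcal{S}}\beta_j(s_j-\tilde s_j)\otimes e_j=-(1\otimes\Phi)(b'-\tilde b')~.
\]
Hence, modulo $U\otimes Y$,
\[
x-\tilde x\equiv(\iota_2\otimes1)(b'-\tilde b')+(\iota_1\otimes1)\big(b''-\tilde b''-(1\otimes\Phi)(b'-\tilde b')\big)~.
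\]
The images of $\iota_1$ and $\iota_2$ are independent. So the event in \eqref{eq-collision} forces both $b'-\tilde b'$ and $b''-\tilde b''$ to lie in $\F^k\otimes(Y+\Phi Y)$.

By Lemma \ref{lem-modules}(a), the preimage of $Y+\Phi Y$ in $\F^X$ has dimension at most $2|J|+2r+1$. A vector in this preimage is determined by its coordinates in some fixed set $X_0\subset X$ of at most that size. Thus, once we know all the $\tilde V_y$, and the $V_y$ with $y\in[k]\times X_0$, the event prescribes every other $V_y$ modulo $p$. The $V_y$ are independent and $\rho_y\ge1/q$, so \eqref{eq-collision} follows.

\medskip\noindent\emph{The second moment.}
For a linear functional $\varphi$ on $U\otimes M$, put $\widehat x(\varphi)=\E\,\psi(\varphi(x))$, with $\psi$ as in the proof of Lemma \ref{lem-kazhdan}. Given $T$ and $b$, the $\chi^2$-divergence of the law of $a$ from the uniform law is
\[
\chi^2=\sum_{\varphi\ne0,\ \varphi\perp E_T}|\widehat x(\varphi)|^2~.
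\]
For $\varphi\ne0$, let $J(\varphi)$ be the set of $j\in\mathcal{S}$ such that $\varphi$ vanishes on $U\otimes e_j$. By Lemma \ref{lem-modules}(e), $|J(\varphi)|<p$. For each $j\in\mathcal{S}\setminus J(\varphi)$, independently, $\varphi$ vanishes on $\im c_j\otimes e_j$ with probability $q^{-k}$. If $|J|<p$, then $\dim Y_J=|J|$, and orthogonality of characters gives
\[
\sum_{\varphi\perp U\otimes Y_J}|\widehat x(\varphi)|^2=q^{u(p-|J|)}\Pr[x-\tilde x\in U\otimes Y_J]~.
\]
Averaging over $T$ and applying \eqref{eq-collision},
\begin{align*}
\E\chi^2&\le\sum_{J\subset\mathcal{S},\ |J|<p}q^{-k(m-|J|)}\,q^{u(p-|J|)}\,q^{k(2|J|+2r+1)}\prod_{y\in I}\rho_y\\
&\le q^{up-km}\,q^{k(2r+1)}\,\big(1+q^{-(u-3k)}\big)^m\prod_{y\in I}\rho_y~.
\end{align*}
Since $u\ge4k$, the third factor is at most $2$. Since $r\le2m/k^3$, the second is $e^{O(p)}$. By \eqref{eq-u} and Claim \ref{clm-atoms},
\[
\E\chi^2\le\exp(Ckp-D\log R)~,
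\]
which is at most $e^{-kp}$ when $R$ is a large enough constant. Total variation distance is at most $\frac12\sqrt{\chi^2}$, so $(T,b,a)$ is within $O(p^{-1/2})$ of uniform. This proves Lemma \ref{lem-upper}, and with it Theorem \ref{thm-1}.
\end{proof}

\section{The non-backtracking walk}\label{sec::nb}

\begin{proof}[Proof of Theorem \ref{thm-2}]
In this section $\lambda$ is again the second largest absolute value of an eigenvalue. Let $\widetilde P^{(s)}$ be the $s$-step transition matrix of the non-backtracking walk on the vertices, and let $\mu(s)$ be its norm on the functions of mean zero.

It is shown in \cite[Section 2]{ABLS} that the eigenvalues of $\widetilde P^{(s)}$ are
\[
\frac1{(d-1)^{s/2}}\left[\frac{d-1}{d}\,\mathsf U_s(x_i)-\frac1d\,\mathsf U_{s-2}(x_i)\right]~,\qquad x_i=\frac{\lambda_i}{2\sqrt{d-1}}~,
\]
where the $\lambda_i$ are the eigenvalues of the graph and $\mathsf U_s$ is the Chebyshev polynomial of the second kind. If $2x=\zeta+\zeta^{-1}$ with $|\zeta|\ge1$, then $|\mathsf U_s(x)|\le(s+1)|\zeta|^s$. Hence $\mu(s)\le(s+1)\widetilde\rho^{\,s}$, where $\widetilde\rho$ is the non-backtracking mixing rate. By \cite[Theorem 1.1 and Corollary 1.2]{ABLS}, $\widetilde\rho\le\max\{\lambda/d,(d-1)^{-1/2}\}$. So Lemma \ref{lem-gap} provides an $r_0=k^{O(1)}$ such that $\mu(r)\le p^{-3}$ for all $r\ge r_0$.

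Lift the lazy walk to the $d$-regular tree. Its law at time $t_1$ is then seen to be $\sum_sw_s\widetilde P^{(s)}(o,\cdot)$, where $o$ is the starting vertex and $w$ is the law of the distance from the root in the tree. This law has mass $1-o(1)$ within $t_1^{2/3}$ of $\kappa t_1$, where $\kappa=(d-2)/(2d)$.

Take $t_1=t_+$ first. By Lemma \ref{lem-lower} and convexity, some $s\ge\kappa t_+-t_+^{2/3}$ has $\widetilde\dist(s)>\epsilon/2$.

Next take $t_1=t+\ell^3$. Let $\Omega$ be the set of vertices which have probability at most $2/(\epsilon n)$ under the lazy walk at time $t_1$. By Lemma \ref{lem-upper}, this law has overlap at least $\epsilon$ with the uniform law. Since $|\Omega^c|\le\epsilon n/2$, the set $\Omega$ has probability at least $\epsilon/2$.

The values of $s$ with $w_s<t_1^{-2}$ have total weight $o(1)$. So some $s\le\kappa t_1+t_1^{2/3}$ satisfies $w_s\ge t_1^{-2}$ and $\widetilde P^{(s)}(o,\Omega)\ge\epsilon/3$. On $\Omega$, the density of $\widetilde P^{(s)}(o,\cdot)$ with respect to the uniform law is at most $2t_1^2/\epsilon\le p^3$.

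Let $r\ge r_0$. Let $F$ be the density of the non-backtracking walk at time $s+r$, restricted to the event that it is in $\Omega$ at time $s$. From time $s$ on, the walk is a fresh non-backtracking walk conditioned on an event of probability $(d-1)/d$. Therefore, with norms and expectations taken under the uniform law,
\[
\E F\ge\epsilon/3~,\qquad\|F\|_2\le\frac d{d-1}\big(1+p^3\mu(r)\big)\le3~.
\]
By the Cauchy--Schwarz inequality,
\[
1-\widetilde\dist(s+r)\ge\E\min\{F,1\}\ge\frac{(\E F)^2}{\E[F\max\{F,1\}]}\ge\frac{\epsilon^2}{90}~.
\]

With $\epsilon'=\epsilon^2/90$, we have shown that
\[
\widetilde t_{\mathrm{mix}}(\epsilon')\ge\kappa t_+-t_+^{2/3}\qquad\text{and}\qquad\widetilde t_{\mathrm{mix}}(1-\epsilon')\le\kappa t+O(t^{2/3})~.
\]
Since $t^{2/3}=o(t/k^2)$ and $A$ is arbitrary, the theorem follows.
\end{proof}

\section{Concluding remarks and open problems}\label{sec::conclusion}

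\begin{itemize}
\item We have constructed Cayley graphs of fixed degree whose relaxation time is polylogarithmic in the mixing time, and on which both the simple and the non-backtracking walk have a mixing window of $\tmix^{1-o(1)}$. The conjecture of Peres itself remains open.

\item The two factors of $\log\log n$ in \eqref{eq-main} have different sources. One is the multiplicity $k$, which we took as large as $\log p$ in order to absorb the entropy of the $\lambda_j$ and $\beta_j$ in Lemma \ref{lem-lower}. A finer analysis might remove it. The other arises because each coordinate holds about $\log p$ bits, of which only $O(1)$ fluctuate with the range of $\beta$. We see no way around this loss in the present construction. Are there transitive graphs of bounded degree with spectral gap $(\log\log n)^{-O(1)}$ and no cutoff?

\item The gap is not constant because the subgroups $K$ and $L$ are each mixed fully before the other one acts. Is the mixing window of every transitive expander $O(\sqrt{\log n})$, or at least $O((\log n)^{1-c})$ for some $c>0$? By Theorem \ref{thm-1}, the implied constant in such a bound could not depend polynomially on the inverse of the spectral gap if $c$ is to be independent of the gap.
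\end{itemize}

\end{document}
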